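\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\Orth}{\mathrm O}
\newcommand{\Grit}{\operatorname{Grit}}
\newcommand{\Borch}{\operatorname{Borch}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title{Sums of Borcherds products}
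\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F55, 11F27, 14G35, 32U15}
\keywords{Orthogonal modular forms, Borcherds products, basis problem, hyperplane arrangements, theta blocks, ball quotients}

\begin{abstract}
We ask which orthogonal modular forms are sums of Borcherds products. For every even lattice of signature $(l,2)$ with $l\ge3$, we prove that the quotients of holomorphic Borcherds products for the discriminant kernel generate the field of modular functions, and that these products span a subspace of density one in the modular forms of large admissible weight. They need not span all cusp forms, but the defect disappears when the level may grow: above a weight depending only on $l$, every cusp form for every congruence subgroup is a sum of holomorphic Borcherds products. Consequently every modular form with poles on a hyperplane arrangement, of any weight, is a sum of meromorphic Borcherds products. For $l\le7$ the pullbacks of one theta block lift generate all cusp forms of large weight divisible by four. We also treat ball quotients, including compact ones.
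\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Borcherds products for a fixed group}
Generators of algebras of orthogonal modular forms are known only for special lattices. Wang and Williams \cite{WW21} enlarged the list considerably by allowing poles on hyperplane arrangements. They found $147$ free algebras, and an important step was their proof that the additive lifts of theta blocks of positive weight and $q$-order one are Borcherds products. Freeness is exceptional, however. For holomorphic forms it is impossible in dimension greater than ten \cite{VS17}, and it occurs for only finitely many groups \cite{LW26}. For a general lattice one needs another source of explicit generators.

Borcherds products \cite{Bor98} are natural candidates, since they exist on every lattice and both their divisors and their Fourier expansions are known. They play the role of the modular units, which generate the function fields of the curves $X(N)$, $N\ge2$ (see \cite{KL81}). They are also a main tool in computations with paramodular forms \cite{GPY15,PSY18}. Bruinier, Burgos and K\"uhn \cite{BBK07} and Bruinier \cite{Bru17} showed that their divisors can be chosen very freely. Those results concern the multiplicative group of Borcherds products. This paper concerns its linear span.

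\begin{theorem}\label{MTH1}
Let $M$ be an even lattice of signature $(l,2)$ with $l\ge3$, and let $\Gamma=\widetilde\Orth^+(M)$ be its discriminant kernel. Let $P_k(\Gamma)$ be the span of the holomorphic Borcherds products in $M_k(\Gamma)$, and let $d$ be the greatest common divisor of the weights of all such products.
\begin{enumerate}
\item The quotients of these products in equal weight generate the field of modular functions for $\Gamma$.
\item As $k\to\infty$ through the multiples of $d$,
$$
\frac{\dim P_k(\Gamma)}{\dim M_k(\Gamma)}\longrightarrow1 .
$$
\end{enumerate}
\end{theorem}

Here a Borcherds product may be defined on any even lattice in $M\otimes\QQ$. If $M=2U\oplus L$, Bruinier's converse theorem \cite[Theorem 5.12]{Bru02} shows that the products in the theorem are defined on $M$ itself, so they are lifts of Jacobi forms of weight zero and index $L$. This case includes the moduli spaces of polarized K3 surfaces of every degree.

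The idea of the proof is as follows. By the mean ergodic theorem, suitable products of rational translates of one Borcherds product have almost constant Petersson norm on a logarithmic scale. A local biholomorphism which preserves all quotients of products must then be an isometry, and the Heegner divisors force it to come from $\Gamma$. Pluripotential theory turns the same sequence into a lower bound for $\dim P_k(\Gamma)$. This last step follows the principle, established by Hisamoto \cite{His13}, that the volume of a birational linear series is a Monge--Amp\`ere mass. Multiplicative Hecke translates of Borcherds products were used for another purpose by Heim and Murase \cite{HM15}.

\subsection{The basis problem}
Density one cannot be improved to equality. For $2U\oplus E_8$, all holomorphic products of positive weight vanish on a common surface (Example \ref{ex:E8}). Our second theorem removes this obstruction by raising the level, with a bound on the weight that is independent of the lattice and of the level.

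\begin{theorem}\label{MTH2}
For every $l\ge3$ there is an integer $k_0(l)$ with the following property. Let $V$ be a rational quadratic space of signature $(l,2)$. Every cusp form of integral weight $k\ge k_0(l)$ for a congruence subgroup of $\Orth^+(V)$ is a finite sum of holomorphic Borcherds products of weight $k$ on $V$.
\end{theorem}

Once poles are allowed, no condition on the weight or at the cusps remains. The following applies to all arrangements at once, whether or not they satisfy the Looijenga condition imposed in \cite{WW21}.

\begin{corollary}\label{MCOR}
Let $\Gamma\le\Orth^+(V)$ be a congruence subgroup. There is an even lattice $M_1\subset V$ such that every meromorphic modular form of integral weight for $\Gamma$ with poles on an arrangement of rational hyperplanes is a finite sum of meromorphic Borcherds products on $M_1$.
\end{corollary}

Theorem \ref{MTH2} is in the spirit of Igusa's description \cite{Igu64} of Siegel modular forms by theta constants, but it involves no normalization. The closest earlier results are for elliptic modular forms. Borisov--Gunnells \cite{BG03} and Khuri-Makdisi \cite{KM12} showed that products of Eisenstein series suffice in weights bounded independently of the level. Raum \cite{Rau18} obtained the cusp forms of large weight from two fixed Eisenstein series by combining products with Hecke operators.

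We also combine these two operations. On a unimodular lattice, Hecke operators extract many Eisenstein series from a Borcherds product that is nonzero at a cusp. Products of $l+2$ of these series approximate Poincar\'e series, and hence span the cusp forms. Other lattices are then treated by restriction. We do not compute $k_0(l)$ or bound the level of the products. We also leave open whether one can take $M_1=M$ in Corollary \ref{MCOR} when $\Gamma=\widetilde\Orth^+(M)$.

\subsection{Theta blocks and ball quotients}
In small dimensions a single product is enough. Let
$$
\Theta=\Grit\big(\vartheta(\tau,z_1)\cdots\vartheta(\tau,z_8)\big)
$$
be the additive lift of weight four on $2U\oplus D_8$. It is a Borcherds product by the theta block identity (\cite[Theorem 8.2]{GPY15}, \cite[Theorem 1.3]{WW21}).

\begin{theorem}\label{MTH3}
There is an absolute constant $k_1$ with the following property. Let $V$ have signature $(l,2)$ with $3\le l\le7$, and let $k\ge k_1$ be divisible by four. Every cusp form of weight $k$ for a congruence subgroup of $\Orth^+(V)$ is a polynomial in the pullbacks of $\Theta$ along isometric embeddings $V\to(2U\oplus D_8)\otimes\QQ$.
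\end{theorem}

The restriction argument also reaches quotients without cusps. There every modular form counts as a cusp form.

\begin{theorem}\label{MTH4}
Let $V_1$ be a Hermitian space over a CM field, of signature $(m,1)$ at one infinite place and positive definite at the others, where $m\ge1$. Above a weight depending only on $\dim_\QQ V_1$, every cusp form for a congruence subgroup of $\mathrm U(V_1)$ is a finite sum of restrictions of holomorphic Borcherds products. In particular, it is a sum of modular forms whose zero divisors are unions of subballs. The analogous statement holds for quadratic spaces over totally real fields which have signature $(m,2)$ at one real place and are positive definite at the others.
\end{theorem}

\subsection{Outline of the paper}
In \S\ref{sec:products} we fix notation and construct the Borcherds products needed later. Theorem \ref{MTH1} is proved in \S\ref{sec:fixed}. In \S\ref{sec:unimodular} we study products of Eisenstein series on unimodular lattices. The remaining results are deduced in \S\ref{sec:restriction}.

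\section{Modular forms and Borcherds products}\label{sec:products}
In this section we recall the facts that we use and prove several existence statements.

\subsection{Orthogonal modular forms}
Let $V$ be a rational quadratic space of signature $(l,2)$ with $l\ge3$, and put $Q(v)=(v,v)/2$. Let $\cA$ be one of the two components of
$$
\{Z\in V\otimes\CC:\ (Z,Z)=0,\ (Z,\bar Z)<0\},
$$
and let $\cD=\cA/\CC^\times$, with invariant measure $d\mu$. The group $\Orth^+(V)$ of rational isometries preserving $\cA$ is dense in $\Orth^+(V_\RR)$. Lattices in $V$ are even and of full rank. A \emph{congruence subgroup} is a subgroup of $\Orth^+(V)$ containing some $\{\gamma\in\Orth^+(M):\gamma\equiv1\bmod N\}$ with finite index.

A \emph{function of weight $k\in\ZZ$} is a holomorphic function $h$ on $\cA$ with $h(tZ)=t^{-k}h(Z)$. For two such functions we put
$$
\langle h,h'\rangle=h\,\overline{h'}\,|(Z,\bar Z)|^k,\qquad\|h\|=\langle h,h\rangle^{1/2}.
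$$
These are functions on $\cD$. A \emph{modular form} is a function of weight $k$ invariant under some congruence subgroup. For $k>0$ it is a cusp form exactly when its norm is bounded. We write $M_k(\Gamma)\supset S_k(\Gamma)$ for the modular forms and cusp forms invariant under $\Gamma$.

The Petersson product of two cusp forms is the mean value of $\langle F,G\rangle$ on $\Gamma\backslash\cD$ for small $\Gamma$. It is invariant under $\Orth^+(V)$. The orthogonal projection onto $S_k(\Gamma)$ is the average over a finite $\Gamma$-orbit, which gives the following.

\begin{lemma}\label{lem:dual}
Let $R$ be a $\Gamma$-stable space of cusp forms of weight $k$ and arbitrary levels. If $S_k(\Gamma)\not\subset R$, then some nonzero $F\in S_k(\Gamma)$ is orthogonal to $R$.
\end{lemma}

For a nonzero isotropic vector $e\in V$, let $c_F(e)$ be the constant Fourier coefficient of a modular form $F$ of weight $k$ on the tube domain $\{Z\in\cA:(Z,e)=1\}$. It is multiplicative in $F$, and
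\begin{equation}\label{eq:constant}
c_F(te)=t^kc_F(e),\qquad c_{F\circ g}(e)=c_F(ge)\qquad(t\in\QQ^\times,\ g\in\Orth^+(V)).
\end{equation}

For $W\in\cA$ we define the kernel
$$
K_W^k(Z)=\big((Z,\bar W)/(W,\bar W)\big)^{-k}.
$$
Let $r_\theta\in\Orth^+(V_\RR)$ multiply $W$ by $e^{i\theta}$ and $\bar W$ by $e^{-i\theta}$, and fix $\{W,\bar W\}^\perp$.

\begin{lemma}\label{lem:kernel}
Every function $h$ of weight $k$ satisfies
\begin{equation}\label{eq:average}
\frac1{2\pi}\int_0^{2\pi}e^{ik\theta}\,h\circ r_\theta\,d\theta=h(W)K_W^k .
\end{equation}
If $\|h\|$ is bounded, $\|K_W^k\|$ is integrable and $\int_\cD\langle h,K_W^k\rangle\,d\mu=0$, then $h(W)=0$.
\end{lemma}
\begin{proof}
Each point of $\cD$ has a unique representative $W+x+q(x)\bar W$, where $x\perp W,\bar W$ runs through a Lie ball centred at $0$ and $q$ is a quadratic form. On this slice $K_W^k=1$, and $e^{-i\theta}r_\theta$ acts by $x\mapsto e^{-i\theta}x$. So \eqref{eq:average} is the mean value property. Since $K_W^k\circ r_\theta=e^{-ik\theta}K_W^k$, the integral in the second claim is unchanged when $h$ is replaced by $e^{ik\theta}h\circ r_\theta$. We may therefore replace $h$ by $h(W)K_W^k$.
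\end{proof}

\subsection{Borcherds products}
Let $M\subset V$ be a lattice. For $\gamma\in M'/M$ and $0<m\in Q(\gamma)+\ZZ$, let $H(m,\gamma)$ be the union of the hyperplanes $v^\perp\subset\cD$ with $v\in\gamma+M$ and $Q(v)=m$. We use three facts.

(B1) Let $f$ be a weakly holomorphic form of weight $1-l/2$ for the Weil representation of $M$, whose coefficients $c(n,\gamma)$ are integers for $n\le0$. Then $\Borch(f)$ is meromorphic of weight $c(0,0)/2$, and transforms with a multiplier of finite order under the stabilizer of $f$ in $\Orth^+(M)$. Its divisor consists of hyperplanes, and its order along $v^\perp$ for primitive $v\in M'$ is $\sum_{j\ge1}c(-j^2Q(v),jv)$. See \cite[Theorem 13.3]{Bor98} and the correction to \cite{Bor99}.

(B2) Let $S$ be the space of cusp forms of weight $1+l/2$ with real coefficients for the dual representation, and let $a_{m,\gamma}\in S^*$ be the coefficient functionals. A finite sum $\sum c_{m,\gamma}q^{-m}(\mathfrak e_\gamma+\mathfrak e_{-\gamma})$ with $c_{m,\gamma}\in\QQ$ is the principal part of a weakly holomorphic form of weight $1-l/2$ if and only if $\sum c_{m,\gamma}a_{m,\gamma}=0$ \cite[Theorem 3.1]{Bor99}. By \cite{McG03}, $S$ has a basis with rational coefficients, and a multiple of this form has integral coefficients.

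(B3) A lift on $M$ is also a lift on each sublattice of finite index. Its restriction to a primitive sublattice of signature $(l_1,2)$, $l_1\ge3$, is a constant multiple of a lift, provided that the subdomain is not contained in its divisor \cite{Ma19}.

A \emph{Borcherds product on $M$} will be a nonzero constant multiple of some $\Borch(f)$ which has integral weight and is invariant under a congruence subgroup. A \emph{Borcherds product on $V$} is one on some lattice in $V$. By (B3) these form a group, which is stable under $\Orth^+(V)$.

The next lemma is a variant of results in \cite{Bru17}.

\begin{lemma}\label{lem:cone}
Let $\Sigma=-\Sigma\subset M'/M$, and let $I$ be a finite set of pairs $(m,\gamma)$ with $\gamma\in\Sigma$. There is a holomorphic Borcherds product on $M$, invariant under $\widetilde\Orth^+(M)$, which vanishes on $H(m,\gamma)$ for all $(m,\gamma)\in I$ and whose input has principal part supported on $\Sigma$. If $\Sigma=\{0\}$, it can be chosen invariant under $\Orth^+(M)$.
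\end{lemma}
\begin{proof}
Let $C\subset S^*$ be the convex cone generated by the $a_{m,\gamma}$ with $\gamma\in\Sigma$. Suppose that $C$ is not a linear subspace. Then some $g\in S$ is nonnegative and not identically zero on $C$, so $g$ has a nonzero component with nonnegative Fourier coefficients. This is impossible, because $g(iy)\to0$ as $y\to0$.

Hence $-\sum_Ia_{m,\gamma}\in C$. This gives a relation as in (B2) whose coefficients are nonnegative, and positive on $I$. They can be chosen rational. Now apply (B1) to a suitable multiple. For the last claim, note that a form of negative weight is determined by its principal part.
\end{proof}

\begin{lemma}\label{lem:noncusp}
Let $\Psi=\Borch(f)$ be a holomorphic Borcherds product on $M$, and let $e\in M$ be primitive and isotropic. Suppose that no coset occurring in the principal part of $f$ contains a vector orthogonal to $e$. Then $c_\Psi(e)\ne0$.
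\end{lemma}
\begin{proof}
The product expansion at $e$ in \cite[Theorem 13.3]{Bor98} involves only components of $f$ whose cosets meet $e^\perp$, and these are holomorphic at $\infty$. The form induced by $f$ on $(M\cap e^\perp)/\ZZ e$ is therefore holomorphic of negative weight. So it is zero, and the Weyl vector is zero. The expansion is then a nonzero constant times a product whose constant term is one.
\end{proof}

\begin{lemma}\label{lem:special}
\noindent
\begin{enumerate}
\item Some Borcherds product on $V$ is a cusp form.
\item There are holomorphic Borcherds products on $V$ of consecutive positive weights.
\item Some holomorphic Borcherds product $\Psi$ on $V$ of positive weight has $c_\Psi\ne0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Fix $M$. The rational isotropic lines and planes form finitely many $\Orth^+(M)$-orbits. For each representative $J$, choose $v\in M\cap J^\perp$ of positive norm. The closure of $v^\perp$ contains the boundary component attached to $J$. Lemma \ref{lem:cone} gives an $\Orth^+(M)$-invariant product vanishing on all these hyperplanes.

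(2) The weak Jacobi form $\psi=-(\vartheta_{D_{11}}|T_-(2))/\vartheta_{D_{11}}$ of \cite[\S4]{WW21} has weight zero, index $D_{11}$, integral coefficients and constant term $2$. The weak Jacobi form
$$
\phi=\vartheta(\tau,3z)/\vartheta(\tau,z)=\zeta+1+\zeta^{-1}+O(q)
$$
has weight zero, index $A_1(4)$ and integral coefficients. Hence $\Borch(\psi\otimes\phi^{\otimes r})$ has weight one on $M_r=2U\oplus D_{11}\oplus rA_1(4)$. It is invariant under $\widetilde{\mathrm{SO}}^+(M_r)$, since this group has no nontrivial characters \cite[Theorem 1.7]{GHS09}.

By the Hasse--Minkowski theorem, $V$ embeds in $M_r\otimes\QQ$ for large $r$. After moving the embedding by a rational isometry, $\cD$ is a subdomain not contained in the divisor. By (B3) we obtain a product $\Psi_1$ of weight one on $V$. Lemma \ref{lem:cone} gives a nonconstant holomorphic product $\Psi_2$ such that $\Psi_1\Psi_2$ is holomorphic.

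(3) Since $V$ is isotropic, it contains a lattice $M=U(2)\oplus\Lambda$. Let $e\in U(2)$ be primitive and isotropic, and let $\Sigma$ be the set of cosets $\gamma$ with $(\gamma,e)$ odd. Apply Lemma \ref{lem:cone} to some nonempty $H(m,\gamma)$ with $\gamma\in\Sigma$, and then Lemma \ref{lem:noncusp}.
\end{proof}

\section{Borcherds products for the discriminant kernel}\label{sec:fixed}
In this section we prove Theorem \ref{MTH1}. Let $\Gamma=\widetilde\Orth^+(M)$ and $X=\Gamma\backslash\cD$. Let $\cP$ be the semigroup of $\Gamma$-invariant holomorphic Borcherds products of positive weight on $V$.

We use a tube domain to view modular forms as functions on $\cD$. Put $dd^c=\frac i\pi\partial\bar\partial$ and
$$
u=-\tfrac12\log|(Z,\bar Z)|,\qquad\omega=dd^cu .
$$
Then $\omega$ is an invariant K\"ahler form. For $\Psi$ of weight $k>0$ we write
$$
\lambda_\Psi=\tfrac1k\log\|\Psi\|=\tfrac1k\log|\Psi|-u .
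$$

\subsection{Products of almost constant norm}
\begin{lemma}\label{lem:flat}
There are $\Psi_1,\Psi_2,\ldots\in\cP$ such that $\lambda_{\Psi_j}\to0$ in $L^1(X)$.
\end{lemma}
\begin{proof}
Let $\cE^p$ be the union of the spaces $L^p(\Gamma'\backslash\cD)$ over all congruence subgroups $\Gamma'$, each formed with the invariant probability measure. The group $\Orth^+(V)$ acts on $\cE^p$ by isometries. Averaging over $\Gamma$ shows that the $\Gamma$-fixed vectors in the Hilbert completion of $\cE^2$ form $L^2(X)$. A vector fixed by $\Orth^+(V)$ is therefore a function on $\cD$ invariant under a dense subgroup of $\Orth^+(V_\RR)$, so it is constant.

Let $\varphi\in\cE^2$. The element of minimal norm in the closed convex hull of the orbit of $\varphi$ is a fixed vector, so it equals the mean value of $\varphi$. Thus convex combinations of translates of $\varphi$ approximate its mean value. These combinations are contractions on $\cE^1$, in which $\cE^2$ is dense. So the same conclusion holds in $\cE^1$.

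Choose $\Psi\in\cP$. The function $\lambda_\Psi$ is integrable on $X$ by \cite{BK03}, and we scale $\Psi$ so that its mean value is zero. Given $\varepsilon>0$, we find $g_1,\dots,g_r\in\Orth^+(V)$, with repetitions allowed, such that $\Psi'=\prod_i\Psi\circ g_i$ satisfies $\|\lambda_{\Psi'}\|_{L^1}<\varepsilon$. Let $\Gamma'\le\Gamma$ be a subgroup of finite index fixing $\Psi'$. Then $\Psi''=\prod_{\gamma\in\Gamma'\backslash\Gamma}\Psi'\circ\gamma$ belongs to $\cP$. Since $\lambda_{\Psi''}$ is an average of translates of $\lambda_{\Psi'}$, its norm is also less than $\varepsilon$.
\end{proof}

\subsection{The field of modular functions}
\begin{lemma}\label{lem:rigid}
If $g\in\Orth^+(V_\RR)$ preserves the zero set of every element of $\cP$, then $g\in\pm\Gamma$.
\end{lemma}
\begin{proof}
Choose a finite set $I$ of pairs whose functionals span $S^*$, and a product $\Psi_0\in\cP$ vanishing on the corresponding divisors. For any pair $(m,\gamma)$, the functional $a_{m,\gamma}$ is a rational combination of those indexed by $I$. We apply (B2) and (B1) and multiply by a power of $\Psi_0$. This gives an element of $\cP$ whose zero set is the union of $H(m,\gamma)$ and the zero set of $\Psi_0$.

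The divisor of $\Psi_0$ is locally finite. Hence there is a nonempty open cone $C\subset V_\RR$ of vectors $v$ of positive norm such that $\Psi_0$ does not vanish identically on $v^\perp$. Let $v\in M'\cap C$. By the first paragraph, $(gv)^\perp$ is one of the hyperplanes of $H(Q(v),v+M)$. Since $g$ is an isometry, $gv\in\pm v+M$.

The set $M'\cap C$ generates $M'$ and meets every coset of $M$. So $g$ preserves $M$, and $M'/M$ is the union of the kernels of $g-1$ and $g+1$. A group is never the union of two proper subgroups. Therefore $g$ acts on $M'/M$ as $1$ or as $-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MTH1} (1)]
Let $\mathcal K\subset\CC(X)$ be the field generated by the quotients in question. It is finitely generated. So it is the function field of the image of a rational map $\pi:X\dashrightarrow\PP^s$ given by elements of $\cP$ of one weight.

Suppose that $\pi$ is not birational onto its image. It is a submersion onto its image on a dense Zariski open set, and it is not injective on any such set. We thus find $\Gamma$-inequivalent points $z,z'\in\cD$ and a biholomorphism $\sigma$ between connected neighbourhoods of them, with $\sigma(z)=z'$ and $\pi\circ\sigma=\pi$.

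For $\Psi\in\cP$, the function $\lambda_\Psi-\lambda_{\Psi_j}$ is a multiple of $\log|\varphi|$ with $\varphi\in\mathcal K$, so it is preserved by $\sigma$. Letting $j\to\infty$ in Lemma \ref{lem:flat} gives $\|\Psi\|\circ\sigma=\|\Psi\|$. Away from the zeros of $\Psi$ we have $dd^c\lambda_\Psi=-\omega$, and hence $\sigma^*\omega=\omega$.

A local holomorphic isometry of $\cD$ extends to an automorphism, so $\sigma$ is induced by some $g\in\Orth^+(V_\RR)$. Since $\|\Psi\|^2$ is real analytic, $\|\Psi\|\circ g=\|\Psi\|$ on $\cD$ for all $\Psi\in\cP$. Lemma \ref{lem:rigid} now shows that $z$ and $z'$ are $\Gamma$-equivalent, a contradiction.
\end{proof}

\subsection{The dimension of the span}
We use the following results of Bedford and Taylor \cite{BT82}. For a locally bounded plurisubharmonic function $w$, the measure $(dd^cw)^l$ gives no mass to proper analytic subsets. It depends weakly continuously on $w$ under locally uniform limits, and under locally bounded limits that increase almost everywhere.

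\begin{proof}[Proof of Theorem \ref{MTH1} (2)]
Put $\nu=\int_X\omega^l$. By \cite{Mum77}, $\dim M_k(\Gamma)\le(\nu+o(1))k^l/l!$. We prove the opposite inequality for $P_k(\Gamma)$. Fix $\varepsilon>0$, and let $\Omega\subset\cD$ be an open set mapping injectively onto a subset of full measure in $X$.

Let $u_j=u+\lambda_{\Psi_j}$ with $\Psi_j$ as in Lemma \ref{lem:flat}. These functions are plurisubharmonic and converge to $u$ in $L^1_{\mathrm{loc}}$. Let $w_i$ be the upper semicontinuous regularization of $\sup_{j\ge i}u_j$. Then $w_i\ge u$, and $w_i\to u$ locally uniformly by Hartogs' lemma \cite[Theorem 3.2.13]{Hor94}. We can therefore choose $i$, and a relatively compact open subset $\Omega'$ of $\Omega\setminus\Div(\Psi_i)$, such that $(dd^cw_i)^l$ has mass greater than $\nu-\varepsilon$ on $\Omega'$. Outside $\Div(\Psi_i)$, the functions $\max(u_i,\dots,u_j)$ are locally bounded and increase to $w_i$ almost everywhere. Hence for some $j$,
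\begin{equation}\label{eq:mass}
\int_{\Omega'}\big(dd^c\max(u_i,\dots,u_j)\big)^l>\nu-\varepsilon .
\end{equation}

Let $k$ be sufficiently divisible. We form a list $\Phi_0,\dots,\Phi_s\in\cP$ of products of weight $k$. It consists of powers of $\Psi_i,\dots,\Psi_j$, together with products whose quotients generate $\CC(X)$. The latter exist by part (1), and we scale them by a small constant so that
$$
\log\max_a|\Phi_a|=k\max(u_i,\dots,u_j)\quad\text{on }\Omega'.
$$
The list defines a birational map from $X$ to a variety $Y\subset\PP^s$. The function $\log\max_a|x_a|$ defines a continuous semipositive metric on $\mathcal O(1)$, whose Monge--Amp\`ere mass on a resolution of $Y$ is $\deg Y$. Outside an analytic subset, $\Omega'$ is identified with an open subset of this resolution. So \eqref{eq:mass} gives $\deg Y>(\nu-\varepsilon)k^l$.

Monomials in the $\Phi_a$ are again Borcherds products. The Hilbert polynomial of $Y$ therefore gives
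$$
\dim P_{rk}(\Gamma)\ge(\nu-\varepsilon)(rk)^l/l!\qquad\text{for large }r.
$$
Every sufficiently large multiple of $d$ is the weight of an element of $\cP$. Multiplying by finitely many such elements, we obtain the same asymptotic bound in all weights divisible by $d$. Now let $\varepsilon\to0$.
\end{proof}

\begin{example}\label{ex:E8}
Let $M=2U\oplus E_8$. For each $m\ge1$, the number of primitive vectors of norm $2m$ in $E_8$ is $240\sum_{r^2\mid m}\mu(r)\sigma_3(m/r^2)>0$, where $\mu$ is the M\"obius function. By the Eichler criterion \cite[Proposition 3.3]{GHS09}, every $\Gamma$-orbit of hyperplanes has a member containing the subdomain attached to $2U$. Thus every element of $\cP$ vanishes on this subdomain. Cusp forms have no common zero in $\cD$. Taking powers of one that is nonzero on the subdomain, we see that $S_k(\Gamma)\not\subset P_k(\Gamma)$ for all sufficiently divisible $k$. So the increase of the level in Theorem \ref{MTH2} is necessary.
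\end{example}

\section{Products of Eisenstein series on unimodular lattices}\label{sec:unimodular}
In this section $M$ is even unimodular of signature $(l,2)$ with $l\ge10$, and we put $n=l+2$, $V=M\otimes\QQ$ and $\Gamma=\Orth^+(M)$. The group $\Gamma$ is transitive on primitive isotropic vectors. Let
$$
\Gamma[N]=\{\gamma\in\Gamma:\ \gamma\text{ acts on }M/NM\text{ as a scalar}\}.
$$

\begin{definition}
A graded algebra $B=\bigoplus_kB_k$ of modular forms on $V$, of arbitrary levels, is \emph{admissible} if it is stable under $\Orth^+(V)$ and contains a form $F$ of positive weight with $c_F\ne0$.
\end{definition}

We fix an admissible algebra $B$. Our aim is to show that it contains the cusp forms of one particular weight for all the groups $\Gamma[N]$.

\subsection{Eisenstein series}
Let $\kappa>n$ be even. For a unimodular lattice $L\subset V$, put
$$
E_L(Z)=\sum_{\pm x}(Z,x)^{-\kappa},
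$$
where $x$ runs through the primitive isotropic vectors of $L$ up to sign. This series converges absolutely to a modular form of weight $\kappa$, with constant term $1$ at each such $x$.

\begin{lemma}\label{lem:spherical}
There is an even $\kappa\ge4n$ such that $E_M\in B_\kappa$.
\end{lemma}
\begin{proof}
Let $F_0\in B$ have positive weight and $c_{F_0}(e)\ne0$, and let $\Gamma'\le\Gamma$ be a subgroup of finite index fixing $F_0$. The power sums $\sum_{\gamma\in\Gamma'\backslash\Gamma}c_{F_0}(\gamma e)^j$ cannot vanish for all $j\ge1$. So the trace of some $F_0^j$ has nonzero constant term. A power of this trace is a form $F_1\in B\cap M_\kappa(\Gamma)$ with $c_{F_1}\ne0$ and $\kappa\ge4n$ even.

Fix an odd prime $p$. A \emph{neighbour} of $M$ in the sense of Kneser is a unimodular lattice $L$ with $[M:M\cap L]=p$. Neighbours correspond to isotropic lines in $M/pM$, so there are fewer than $p^n$ of them. Each is of the form $L=g_LM$ with $g_L\in\Orth^+(V)$. The Hecke operator
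$$
TF=\sum_LF\circ g_L^{-1}
$$
acts on $M_\kappa(\Gamma)$ and preserves $B\cap M_\kappa(\Gamma)$. It also preserves $M^0=\{F\in M_\kappa(\Gamma):c_F=0\}$, and $M_\kappa(\Gamma)=\CC E_M\oplus M^0$.

Write a primitive isotropic vector $x\in M$ as $t_L>0$ times a primitive vector of $L$. Then $TE_M=\beta E_M$, where $\beta=\sum_Lt_L^\kappa$ is independent of $x$. One neighbour contains $x/p$, so $\beta\ge p^\kappa$.

We now bound the eigenvalues of $T$ on $M^0$. On $S_\kappa(\Gamma)$ they have absolute value at most $p^n$, as one sees from the norm $\sup\|F\|$. For a rational isotropic plane $J$, let $F_J$ be the zeroth Fourier--Jacobi coefficient of $F\in M^0$ along $J$. It is an elliptic cusp form of weight $\kappa$, evaluated on the lattice $(Z,J\cap M)\subset\CC$. Let $a_M(Z,J)$ be the covolume of this lattice. There are finitely many $\Gamma$-orbits of planes $J$, so
$$
|F|_\partial=\sup_{Z,J}|F_J(Z)|\,a_M(Z,J)^{\kappa/2}
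$$
is a norm on $M^0/S_\kappa(\Gamma)$. For a neighbour $L$ we have $a_M\le a_{M\cap L}\le p\,a_L$. It follows that $|TF|_\partial\le p^{n+\kappa/2}|F|_\partial$.

Since $n+\kappa/2<\kappa$, the number $\beta$ is not an eigenvalue on $M^0$. The projection onto $\CC E_M$ is therefore a polynomial in $T$, and we apply it to $F_1$.
\end{proof}

We keep this $\kappa$ from now on. Two primitive isotropic vectors $x,x'\in M$ lie in the same \emph{class modulo $N$} if $x'\equiv tx\bmod N$ for a unit $t$ of $\ZZ/N\ZZ$. Let $E_{N,x}$ be the part of the series $E_M$ supported on the class of $x$.

\begin{lemma}\label{lem:partial}
All the series $E_{N,x}$ belong to $B_\kappa$.
\end{lemma}
\begin{proof}
Let $e\in M$ be primitive and isotropic. Write $M=(\ZZ e+\ZZ e')\oplus\Lambda$ with $e'$ isotropic and $(e,e')=-1$, and let $L=(\ZZ N^{-1}e+\ZZ Ne')\oplus\Lambda$. Then $E_L$ is a translate of $E_M$, so $E_L\in B$. A primitive isotropic vector $x=ae+be'+y\in M$, with $y\in\Lambda$, is $N/m(x)$ times a primitive vector of $L$, where
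$$
m(x)=N^2/\gcd(N^2,Ny,b).
$$
Hence
\begin{equation}\label{eq:neighbour}
N^{-\kappa}E_L=\sum_{\pm x}m(x)^{-\kappa}(Z,x)^{-\kappa}.
\end{equation}

We check that $m(x)$ depends only on the class of $x$. Let $p\mid N$ be prime, $r=\ord_pN$ and $s=\min(2r,r+\ord_py,\ord_pb)$. If $p\nmid y$ or $p^r\nmid b$, then $s=\min(r,\ord_pb)$. Otherwise $a$ is prime to $p$, and $ab=Q(y)$ gives $\ord_pb=\ord_pQ(y)$. Changing $y$ modulo $p^r$ leaves $\min(2r,r+\ord_py)$ unchanged, and it changes $Q(y)$ by a multiple of $p^{\min(2r,r+\ord_py)}$. In both cases $s$ depends only on the class.

Next we count the classes modulo $p^r$ with a given value of $j=\ord_pm(x)=2r-s$. If $j<r$, then $p^r\mid b$ and $p^{r-j}\mid y$, and the class is determined by $y/a\bmod p^r$. This leaves at most $p^{jl}$ classes. If $j\ge r$, there are at most $p^{rn}\le p^{jn}$ classes in total. So at most $m^n$ classes modulo $N$ have $m(x)=m$, and the class with $m=1$ is that of $e$.

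Let $e$ run through representatives of the classes modulo $N$. Then \eqref{eq:neighbour} expresses elements of $B$ in terms of the $E_{N,x}$ by a square matrix. Its diagonal entries are $1$, and the other entries in each row sum to at most $\sum_{m\ge2}m^{n-\kappa}<1$. Such a matrix is invertible.
\end{proof}

\subsection{Poincar\'e series attached to isotropic bases}
Let $\cX$ be the set of tuples $x=(\pm x_1,\dots,\pm x_n)$ of primitive isotropic vectors of $M$, each taken up to sign, which are linearly independent and satisfy $(x_i,x_j)\ne0$ for $i\ne j$. The group $\Gamma/\{\pm1\}$ acts freely on $\cX$. We consider the functions of weight $n\kappa$
$$
h_x(Z)=\prod_{i=1}^n(Z,x_i)^{-\kappa}.
$$

\begin{lemma}\label{lem:bounded}
The sum $\sum_{x\in\cX}\|h_x\|$ is bounded on $\cD$. Consequently
\begin{equation}\label{eq:summable}
\sum_{x\in\Gamma\backslash\cX}\int_\cD\|h_x\|\,d\mu<\infty .
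\end{equation}
\end{lemma}
\begin{proof}
Fix $Z$, and let $|v|^2=(v,v)+4|(Z,v)|^2/|(Z,\bar Z)|$ be its positive definite majorant. Then $|(v,v')|\le|v||v'|$ and $\|h_x\|=\prod_i(2/|x_i|)^\kappa$. All implied constants below are independent of $Z$. Let $\delta$ be the minimum of $1$ and the lengths of the nonzero vectors of $M$.

The lattice vectors of length less than one span a totally isotropic space, which has dimension at most two. So there are $O(\delta^{-2})$ of them. Covering by balls of radius $1/4$, we find $O(R^n\delta^{-2})$ lattice vectors of length at most $R$, for $R\ge1$. Therefore
\begin{equation}\label{eq:counts}
\sum_{v\in M}\max(1,|v|)^{-3n}=O(\delta^{-2}),\qquad\sum_{v\in M,\ |v|\ge1/\delta}|v|^{-3n}=O(\delta^{2n-2}).
\end{equation}

Let $x\in\cX$, and order its entries by increasing length. Since $|x_1||x_2|\ge1$, only $x_1$ can be shorter than one. If it is, then
$$
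\prod_i|x_i|\ge\prod_{i\ge3}|x_i|\ge\prod_{i\ge2}|x_i|^{(n-2)/(n-1)}\ge\prod_{i\ge2}|x_i|^{3/4}.
$$
As $\kappa\ge4n$, in either case $\|h_x\|=O(\prod_i\max(1,|x_i|)^{-3n})$. Moreover $|x_n|\ge1/\delta$, because a shortest vector of $M$ cannot be orthogonal to a basis of $V$. By \eqref{eq:counts} the sum over $\cX$ is $O(\delta^{-2(n-1)}\delta^{2n-2})=O(1)$. Integrating it over $\Gamma\backslash\cD$ gives \eqref{eq:summable}.
\end{proof}

We now choose one element of $\cX$ whose orbit can be isolated by congruences. Write $M=(\ZZ e_1+\ZZ e_2)\oplus\Lambda$ with $e_1,e_2$ isotropic and $(e_1,e_2)=-1$. The lattice $\Lambda\cong E_{10}\oplus E_8\oplus\dots\oplus E_8$ has a basis of simple roots $\alpha_3,\dots,\alpha_n$. Put $e_i=e_1+e_2+\alpha_i$ for $i\ge3$. Then $e=(e_1,\dots,e_n)$ is a $\ZZ$-basis of $M$ consisting of isotropic vectors. For $i<j$ we have
\begin{equation}\label{eq:gram}
(e_i,e_j)=-1\quad\text{if }i\le2,\qquad(e_i,e_j)\in\{-2,-3\}\quad\text{if }i\ge3 .
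\end{equation}
Let $\cX_N$ be the set of tuples $x$ such that each $x_i$ lies in the class of $e_i$ modulo $N$. It is stable under $\Gamma[N]$, and it is contained in $\cX$ for $N\ge4$.

\begin{lemma}\label{lem:isolate}
\noindent
\begin{enumerate}
\item For $N\ge4$, each $\Gamma$-orbit in $\cX$ meets $\cX_N$ in at most one $\Gamma[N]$-orbit.
\item The only $\Gamma$-orbit in $\cX$ which meets every $\cX_N$ is that of $e$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Suppose that $x,\gamma x\in\cX_N$. Then $\gamma x_i\equiv s_ix_i\bmod N$ with units $s_i$. By \eqref{eq:gram}, $s_1s_2\equiv s_1s_j\equiv s_2s_j\equiv1$ for $j\ge3$, so all $s_i$ agree. The $x_i$ form a basis of $M/NM$, and hence $\gamma\in\Gamma[N]$.

(2) Suppose that for each $N$ there are $\gamma_N\in\Gamma$ and units $t_i$ with $\gamma_Nx_i\equiv t_ie_i\bmod N$. The integers $(x_1,x_j)$, $j\ge2$, and $(x_2,x_3)$ are units modulo every $N$, so they are $\pm1$. We choose signs so that $(x_1,x_j)=-1$ for $j\ge2$. Then $t_j\equiv t_1^{-1}$ for $j\ge2$, and $(x_2,x_3)\equiv-t_2^2$. Taking $N=3$ shows that $(x_2,x_3)=-1$. Thus for each $N$ all $t_i$ are equal to one unit $t$ with $t^2\equiv1$.

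It follows that $x$ and $e$ have the same Gram matrix. So $x=ge$ for some $g\in\Orth(M)$, and $g'=\pm\gamma_7g$ is congruent to $1$ modulo $7$ for a suitable sign. It remains to show that $g'$ preserves $\cA$, that is, that its spinor norm is positive. Since $M$ is unimodular, this spinor norm has even order at every odd prime, so it is represented by $\pm1$ or $\pm2$. It is a square in $\QQ_7$, because $g'$ lies in a pro-$7$ group. This excludes $-1$ and $-2$.
\end{proof}

\begin{theorem}\label{th:unimodular}
The algebra $B$ contains $S_{n\kappa}(\Gamma[N])$ for every $N$, and this space is nonzero for $N\ge4$. Moreover, $\|K_W^{n\kappa}\|$ is bounded and integrable on $\cD$.
\end{theorem}
\begin{proof}
Put $k=n\kappa$. The function $h_e$ has no zeros, so by \eqref{eq:average} the kernel $K_W^k$ is a constant times a weighted average of translates of $h_e$. Lemma \ref{lem:bounded} now gives the last claim. For $N\ge4$, Lemmas \ref{lem:partial} and \ref{lem:bounded} show that
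$$
G_N=\prod_{i=1}^nE_{N,e_i}=\sum_{x\in\cX_N}h_x
$$
lies in $B\cap S_k(\Gamma[N])$. It is nonzero because each factor has a nonzero constant term.

Let $F\in S_k(\Gamma[N_0])$ be orthogonal to all cusp forms in $B_k$. By Lemma \ref{lem:dual} it suffices to prove that $F=0$. For $N_0\mid N$, unfolding the Petersson product of $F$ and $G_N$ gives
$$
0=\sum_{x\in\Gamma[N]\backslash\cX_N}\int_\cD\langle F,h_x\rangle\,d\mu .
$$
By Lemma \ref{lem:isolate} (1), the terms belong to distinct $\Gamma$-orbits. They are therefore dominated by $\sup\|F\|$ times the terms of \eqref{eq:summable}. Take $N=r!$ and let $r\to\infty$. The sets $\cX_N$ decrease, so by Lemma \ref{lem:isolate} (2) every orbit except that of $e$ eventually disappears. We conclude that $\int_\cD\langle F,h_e\rangle\,d\mu=0$.

Let $g\in\Orth^+(V)$, and choose an integer $m\ge1$ such that $mg$ and $mg^{-1}$ map $M$ into $M$. Then $F\circ g$ is invariant under $\Gamma[m^2N_0]$, and it is again orthogonal to the cusp forms in $B_k$. Hence
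$$
\int_\cD\langle F\circ g,h_e\rangle\,d\mu=0 .
$$
By density and dominated convergence this holds for all $g\in\Orth^+(V_\RR)$. In particular $\int_\cD\langle F,h_e\circ r_\theta\rangle\,d\mu=0$ for every $W$ and $\theta$. Averaging over $\theta$ gives $\int_\cD\langle F,K_W^k\rangle\,d\mu=0$, and Lemma \ref{lem:kernel} gives $F(W)=0$.
\end{proof}

\section{Restriction to subdomains}\label{sec:restriction}
In this section we pass from unimodular lattices to arbitrary ones and to complex balls. We keep the notation of \S\ref{sec:unimodular}.

\subsection{A restriction theorem}
Let $\FF$ be a totally real field or a CM field, and let $V_1$ be a quadratic or Hermitian space over $\FF$, respectively. We assume that $V_1$ has signature $(m,2)$, respectively $(m,1)$, at an embedding $\sigma$ of $\FF$, where $m\ge1$, and that it is positive definite at the other infinite places. The case $\FF=\QQ$ is included.

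The trace form makes $V_1$ a rational quadratic space of signature $(l_1,2)$. By the Hasse--Minkowski theorem it embeds in $V$ if $l\ge l_1+3$, which we assume. Let $V_1^\sigma\subset V_1\otimes_\QQ\CC$ be the eigenspace of $\FF$ for $\sigma$. We can choose the embedding so that $\cA_1=\cA\cap V_1^\sigma$ is the cone over the symmetric domain $\cD_1$ of $V_1$. The group of isometries of $V_1$ over $\FF$ preserving $\cA_1$ is identified with
$$
H=\{g\in\Orth^+(V):\ g\text{ is trivial on }V_1^\perp\text{ and }\FF\text{-linear on }V_1\}.
$$
Put $\Delta=H\cap\Gamma$ and $\Delta(N)=H\cap\Gamma[N]$. Since $V_1^\perp\ne0$, the elements of $\Delta(N)$ are congruent to $1$ modulo $N$. So every congruence subgroup of $H$ contains some $\Delta(N)$.

The quotient $\Delta\backslash\cD_1$ has finite volume. Cusp forms on $\cA_1$ are the modular forms of bounded norm, and they form a finite-dimensional space for each weight and level. Thus Lemma \ref{lem:dual} holds on $\cA_1$. Lemma \ref{lem:kernel} also holds on $\cA_1$ for $W\in\cA_1$, because $\cD_1$ is a linear section of the Lie ball in its proof.

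The next proof isolates one coset of a Poincar\'e series by shrinking a congruence subgroup. This device is familiar from work on restrictions of automorphic forms, such as \cite{BS91}.

\begin{theorem}\label{th:restriction}
Let $B$ be an admissible algebra, and let $d$ be the greatest common divisor of the weights in which it is nonzero. There is a constant $k_B$, depending only on $B$, with the following property. If $d\mid k$ and $k\ge k_B$, then every cusp form of weight $k$ on $\cA_1$ for a congruence subgroup of $H$ is the restriction of a cusp form in $B_k$.
\end{theorem}
\begin{proof}
By Theorem \ref{th:unimodular}, $B$ contains a nonzero cusp form of weight $n\kappa$. So it contains nonzero cusp forms in all sufficiently large weights divisible by $d$. We choose $k_B$ so that it contains one, say $\Psi$, of weight $a=k-n\kappa$.

Let $f$ be a cusp form of weight $k$ on $\cA_1$ which is orthogonal to the restrictions of all cusp forms in $B_k$. By Lemma \ref{lem:dual} it suffices to show that $f(W)=0$ for each $W\in\cA_1$. Put $K=K_W^{n\kappa}$.

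We first note that $\sum_{\gamma\in\Gamma}\|K\circ\gamma\|$ is bounded on $\cD$. Up to a constant, $\|K\|(Z)$ equals
$$
\rho(Z,W)=|(Z,\bar Z)(W,\bar W)|^{n\kappa/2}\,|(Z,\bar W)|^{-n\kappa}.
$$
This function is symmetric and invariant. By the mean value inequality, $\rho(Z,\gamma^{-1}W)$ is at most a constant times the integral of $\rho(Z,\cdot)$ over the unit ball about $\gamma^{-1}W$. These balls have bounded overlap, and $\int_\cD\rho(Z,\cdot)\,d\mu$ is finite and independent of $Z$. This proves the claim. Integrating over $\Delta\backslash\cD_1$, we obtain
\begin{equation}\label{eq:cosets}
\sum_{\gamma\in\Gamma/\Delta}\int_{\cD_1}\|K\circ\gamma\|\,d\mu<\infty .
\end{equation}

The series $\sum_{\gamma\in\Gamma[N]}K\circ\gamma$ is a cusp form for $\Gamma[N]$, so it lies in $B$ by Theorem \ref{th:unimodular}. Let $N\ge3$ be such that $\Delta(N)$ fixes $f$ and $\Psi$. Multiplying the series by $\Psi$, pairing with $f$ and unfolding gives
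\begin{equation}\label{eq:unfold}
0=\sum_{\gamma\in\Gamma[N]/\Delta(N)}\int_{\cD_1}\langle f,\Psi\cdot(K\circ\gamma)\rangle\,d\mu .
\end{equation}
The index set injects into $\Gamma/\Delta$, so the terms are dominated by a constant times those of \eqref{eq:cosets}.

Suppose that a coset $\gamma\Delta$ meets every $\Gamma[N]$, say $\gamma\delta_N\equiv t_N\bmod N$ with $\delta_N\in\Delta$. Let $v\in M\cap V_1^\perp$ be primitive. Then $\gamma v\equiv t_Nv\bmod N$ for all $N$, so $\gamma v=\pm v$. Replacing $\gamma$ by $\pm\gamma$, we get $t_N\equiv1$ and $\gamma\equiv\delta_N^{-1}\bmod N$ for all $N$. The subgroup $H\subset\Orth^+(V)$ is cut out by affine linear equations with integral coefficients. The element $\gamma$ satisfies them modulo every $N$, and so $\gamma\in\Delta$.

Thus only the cosets $\pm\Delta$ survive in \eqref{eq:unfold} as $N=r!\to\infty$. They contribute equally, since $n\kappa$ is even. The same argument applies to every translate of $\Psi$, which gives
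$$
\int_{\cD_1}\langle f,(\Psi\circ g)K\rangle\,d\mu=0
$$
for all $g\in\Orth^+(V)$. By dominated convergence this extends to $g\in\Orth^+(V_\RR)$. Choose $g$ with $\Psi(gW)\ne0$, replace it by $gr_\theta$, and average using \eqref{eq:average}. Since $K_W^aK=K_W^k$, we find $\int_{\cD_1}\langle f,K_W^k\rangle\,d\mu=0$. Lemma \ref{lem:kernel} gives $f(W)=0$.
\end{proof}

\subsection{Proofs of the remaining results}
\begin{proof}[Proof of Theorems \ref{MTH2} and \ref{MTH4}]
Let $V_1$ be the given space, and let $l$ be the least integer with $l\ge\max(10,l_1+3)$ and $l\equiv2\bmod8$. Let $B$ be the span of the holomorphic Borcherds products on $V$. By Lemma \ref{lem:special} (2) and (3), it is an admissible algebra with $d=1$. The constant $k_B$ depends only on $l_1$. By Theorem \ref{th:restriction}, every cusp form of weight $k\ge k_B$ on $\cA_1$ is a finite sum of restrictions of holomorphic Borcherds products of weight $k$.

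We discard the restrictions that are identically zero. Each of the others vanishes exactly along a union of hyperplane sections of $\cD_1$. This proves Theorem \ref{MTH4}. If $\FF=\QQ$ and $l_1\ge3$, they are Borcherds products on $V_1$ by (B3), which proves Theorem \ref{MTH2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MTH3}]
The lattice $L=2U\oplus D_8$ has index two in $M=2U\oplus E_8$. In the standard coordinates $\varepsilon_1,\dots,\varepsilon_8$, the Borcherds input of $\Theta$ has principal part supported on the coset $\varepsilon_1+L$ (see \cite[\S4]{WW21}). Choose $w\in U$ with $(w,w)=-2$. Then
$$
e=\varepsilon_1+\dots+\varepsilon_8+2w
$$
is a primitive isotropic vector of $L$, and its product with every vector of $\varepsilon_1+L$ is odd. By Lemma \ref{lem:noncusp}, $c_\Theta(e)\ne0$. So the rational translates of $\Theta$ generate an admissible algebra with $d=4$. Theorem \ref{th:restriction} applies to it whenever $l_1\le7$.
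\end{proof}

\begin{proof}[Proof of Corollary \ref{MCOR}]
Now let $V$ and $\Gamma$ be as in the corollary, and let $M$ be a lattice preserved by $\Gamma$. By Baily--Borel, the algebra $M_*(\Gamma)$ has finitely many generators $F_1,\dots,F_r$. Let $\Psi_0$ be a Borcherds product which is a cusp form, as in Lemma \ref{lem:special} (1). Theorem \ref{MTH2} applies to $F_i\Psi_0^j$ for large $j$. Hence each $F_i$ is a finite sum of meromorphic Borcherds products. By (B3), all the products that occur are defined on one sublattice $M_1\subset M$.

Let $F$ be a modular form for $\Gamma$ with poles on finitely many $\Gamma$-orbits of rational hyperplanes. These lie in finitely many divisors $H(m,0)$ of $M$. Lemma \ref{lem:cone} with $\Sigma=\{0\}$ gives an $\Orth^+(M)$-invariant Borcherds product $\Psi$ on $M$ such that $F\Psi$ is holomorphic. Then $F\Psi$ is a polynomial in the $F_i$. Expanding this polynomial and dividing by $\Psi$ expresses $F$ as a sum of Borcherds products on $M_1$.
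\end{proof}

\end{document}
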